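\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\Abn}{\operatorname{Abn}}

\begin{document}

\title{Branching and the Sard Conjecture in Corank Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Sard conjecture of sub-Riemannian geometry for generic distributions. The conjecture is known to hold generically in corank one. We show that this theorem extends to no other corank. In every sufficiently large dimension $n$, and for every odd rank $3\le k\le n-2$, there is a nonempty open set of smooth distributions whose singular curves from some point cover an open set. The reason is that, in odd rank, singular curves can branch in a way that survives perturbation. We draw three consequences. For odd rank at least three and large dimension, the conjecture holds generically if and only if the corank is one. It fails for a polynomial distribution of step two and corank two. In corank one, singular curves from a point can robustly cover a hypersurface.
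\end{abstract}

\section{Introduction}

A basic question in sub-Riemannian geometry is how much of a manifold can be reached from one point along singular curves. These curves are the critical points of the endpoint map, so their endpoints are its critical values. The Sard conjecture of Zhitomirskii and Montgomery asserts that these values form a set of measure zero for every bracket-generating distribution. Lerario, Rizzi, and Tiberio (2026) recently disproved it. Their example is built from infinitely many bumps accumulating at a flat point, which leaves open whether the conjecture holds for \emph{generic} distributions.

The question is sharpest in small corank, where a singular curve has few possible multipliers. Belotto da Silva, Parusi\'nski, and Rifford (2025) prove the conjecture for generic distributions of corank one, in every dimension. We show that their theorem fails already in corank two.

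We begin with systems of three Hamiltonians, to which singular curves of odd rank can be reduced. Their trajectories follow a vector field that vanishes on a submanifold of codimension three. We give a condition at a single point under which that point is joined to an entire open subset of this submanifold (Theorem~\ref{thm:fill}).

We then realize the condition by distributions and show that it is stable. There is an $n_0$ such that, for $n\ge n_0$ and odd $k$ with $3\le k\le n-2$, the conjecture fails on a nonempty open set of distributions of rank $k$ in dimension $n$ (Theorem~\ref{thm:main}). For each of them, arbitrarily short singular curves from one point cover an open set. Every corank $c\ge2$ occurs. We do not treat even rank, and our $n_0$ is very large.

The mechanism is branching. A singular curve must keep one common multiplier along its whole length, and this normally determines its direction. At a zero of the vector field, however, the curve may leave along any incoming or outgoing orbit. Connections between zeros can be transverse, so a network of connections persists under perturbation. We construct a network with a circuit at each scale $2^{-j}$. The numbers of turns at successive scales then act as the digits of the endpoint. In this way the lifted curves cover a hypersurface in the space of multipliers taken up to scale. That space has dimension $n+c-1$, so the hypersurface has dimension $n+c-2$. It is large enough to project onto an open set exactly when $c\ge2$.

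We give three applications. The first determines, for odd rank and large dimension, when the conjecture holds generically (Corollary~\ref{cor:generic}). The second is a polynomial counterexample of step two (Corollary~\ref{cor:poly}). The third shows that the generic theorem in corank one cannot be improved to a dimension bound below $n-1$ (Corollary~\ref{cor:one}).

\paragraph{Related Literature:} The conjecture is discussed by Montgomery (2002, Section 10.2) and Agrachev (2014). Positive results cover generic and analytic distributions in dimension three (Zelenko and Zhitomirskii, 1995; Belotto da Silva, Figalli, Parusi\'nski, and Rifford, 2022) and Carnot groups of step two (Agrachev, Gentile, and Lerario, 2015; Le Donne et al., 2016). Chitour, Jean, and Tr\'elat (2006) show that, generically, each nonconstant singular curve has a unique multiplier up to scale. The closest positive result is the generic theorem in corank one cited above. The conjecture for \emph{minimizing} singular curves holds in corank two and for generic distributions (Rifford, 2023). Our results show that neither statement extends to all singular curves.

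The closest negative results are those of Lerario, Rizzi, and Tiberio (2026), of rank two in dimension four, and Wang and Zelenko (2026), whose example is equiregular. Both encode the endpoint by choices made at infinitely many scales, following Kupka (1965), and we use the same principle. Both examples are non-analytic, and neither is shown to survive perturbation. Our focus is on stability: the choices are forced by a finite jet, and so they remain available for all nearby distributions.

Our proof also draws on dynamics. Boarotto and Vittone (2020) describe singular curves in Carnot groups as concatenations of orbits through equilibria. Stable connections between zeros are familiar for magnetic fields, where they are called separators (see Parnell, Haynes, and Galsgaard, 2010). We follow them using the invariant fibrations of Fenichel (1979) and the scattering map of Delshams, de la Llave, and Seara (2008). We cancel low-order terms by Richardson extrapolation and compute perturbations by a Melnikov-type integral. Our rounding scheme resembles the expansions of R\'enyi (1957), and its stability is in the spirit of the blenders of Bonatti and D\'iaz (1996).

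Section~\ref{sec:setting} gives the setting and a model of branching. Section~\ref{sec:condition} proves the sufficient condition, and Section~\ref{sec:corank} applies it to distributions. Section~\ref{sec:applications} contains the applications, and Section~\ref{sec:conclusion} concludes. The propositions are proved in the Appendix.

\section{Setting and Notion of Branching}\label{sec:setting}

Let $\Delta$ be a smooth distribution of rank $k$ and corank $c=n-k$ on an $n$-manifold $M$. A horizontal curve starting at $q_0$ is \emph{singular} if it is a critical point of the endpoint map on horizontal $W^{1,2}$ curves from $q_0$. Let $\Abn_\Delta(q_0)$ be the set of endpoints of these singular curves. We say that $\Delta$ has the \emph{Sard property} if $\Abn_\Delta(q_0)$ has measure zero for every $q_0$. Distributions carry the Whitney $C^\infty$ topology, and a property is \emph{generic} if it holds on a residual set.

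On a symplectic manifold $(Y,\omega)$, we define $H_f$ by $\omega(\cdot,H_f)=df$ and put $\{f,g\}=H_fg$. On a cotangent bundle, $\omega=dp\wedge dq$.

\begin{definition}
A \textbf{system} is a triple $h_1,h_2,h_3$ of smooth functions on $Y$ with independent differentials. Write $H_i=H_{h_i}$ and $C=\{h_1=h_2=h_3=0\}$. A \textbf{characteristic} is an absolutely continuous curve in $C$ with $\dot\lambda=\sum_iv_iH_i(\lambda)$ and finite \textbf{length} $\int|v|\,dt$.
\end{definition}

Characteristics can be reversed, reparametrized and concatenated. The following form of Dirac reduction relates them to singular curves.

\begin{proposition}\label{prop:reduction}
Let $X_1,\dots,X_k$ be a local frame of $\Delta$ and put $\phi_a=p\cdot X_a$. Suppose that $(\{\phi_a,\phi_b\})_{a,b\ge4}$ is invertible at a nonzero covector $\lambda_0\in\Delta^\perp$. Then, near $\lambda_0$, the set $Y=\{\phi_4=\dots=\phi_k=0\}$ is symplectic, and $h_i=\phi_i|_Y$, $i\le3$, is a system with $C=\Delta^\perp$. Its characteristics, parametrized by length, project to singular curves.
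\end{proposition}

Each element $I$ of the free Lie algebra on the letters $1,2,3$ defines an iterated Poisson bracket $h_I$. We fix a homogeneous basis that contains $1,2,3,[2,3],[3,1],[1,2]$, and write $|I|$ for the degree. Families indexed by $I$ run over this basis and are extended linearly. Put
\[
u=(h_{[2,3]},h_{[3,1]},h_{[1,2]}),\qquad Z=\sum_iu_iH_i,\qquad \Sigma=C\cap\{u=0\}.
\]
The field $Z$ is tangent to $C$ and spans the kernel of $\omega|_C$ where $u\ne0$. Its flow preserves $\omega|_C$. We call the points of $\Sigma$ \emph{nulls}. The nonzero eigenvalues of $DZ$ at a null are those of the \emph{normal matrix} $(H_ju_i)_{ij}$. When this matrix is invertible, so is the Poisson matrix of $(h_1,h_2,h_3,u_1,u_2,u_3)$. Then $\Sigma$ is locally symplectic, of codimension three in $C$.

\begin{definition}\label{def:separator}
Let a vector field vanish on a submanifold $\cN$ of codimension three. An orbit from $a\in\cN$ to $a'\in\cN$ is a \textbf{separator} if:
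\begin{enumerate}
\item[(i)] the linearization has three nonzero real eigenvalues at each end, with signs $(+,+,-)$ at $a$ and $(-,-,+)$ at $a'$;
\item[(ii)] the linearized equation along the orbit has a solution that tends to zero at $-\infty$ and is unbounded at $+\infty$, and a solution with the opposite behavior.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:scattering}
A separator belongs to a locally unique smooth family of separators, which join each $z\in\cN$ near $a$ to a point $S(z)\in\cN$ near $a'$. The \emph{scattering map} $S$ is a local diffeomorphism. If the field depends smoothly on parameters and still vanishes on $\cN$, the family and $S$ depend smoothly on them. The orbits, and their first derivatives in $z$ and in the parameters, converge exponentially at both ends.
\end{proposition}

Thus, following a separator imposes no condition on the starting null. A characteristic can branch wherever several separators meet. The following example contains the network that we use.

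\begin{example}\label{ex:model}
Choose an odd polynomial $f$ whose zeros in $[0,4]$ are exactly $0,1,2,3,4$, with $f'=2$ at $0,2,4$ and $f'=-1$ at $1,3$. It suffices to multiply $\prod_{|j|\le4}(x-j)$ by a positive even polynomial with suitable values at these points. Put
\[
s=\deg f+4,\qquad \kappa=\tfrac14\log2,\qquad V(x)=(f(x_1),f(x_2)).
\]
On $T^*\R^4$, take positions $(y_1,y_2,y_3,R)$ and momenta $(p_1,p_2,p_3,P)$. For $R>0$, write $\rho=\sqrt R$ and $x=(y_1,y_2)/\rho$, and define
\[
(F_1,F_2)=\rho^{s-2}\Bigl(V(x)+\frac\kappa2\,\bigl(x\wedge V(x)\bigr)\,x\Bigr),
\qquad x\wedge V=x_1V_2-x_2V_1.
\]
The expression in parentheses is odd in $x$ and has degree at most $s-2$, which is odd. Hence $F_1,F_2$ are polynomials in $y_1,y_2,R$. The \emph{model system} is
\[
h_1^*=p_1-\kappa y_2P+y_3F_2,\qquad h_2^*=p_2+\kappa y_1P-y_3F_1,\qquad h_3^*=p_3.
\]
With $X_1^*=\partial_{y_1}-\kappa y_2\partial_R$ and $X_2^*=\partial_{y_2}+\kappa y_1\partial_R$, we have
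\[
u=\bigl(F_1,\ F_2,\ 2\kappa P-y_3(X_1^*F_1+X_2^*F_2)\bigr).
\]

Give $y_i,R,p_i,P$ the weights $1,2,s-1,s-2$, and let $\delta_\sigma$ be the corresponding dilation. Then $\omega$ has weight $s$ and $h_I^*$ has weight $s-|I|$. For $|I|=s$, the bracket $h_I^*$ is therefore a constant $\theta_I$. These constants include all derivatives of $F_1$ of order $s-2$ along $X_1^*,X_2^*$. They are not all zero, because $F_1\ne0$ and a polynomial in $y_1,y_2,R$ killed by both fields is constant.

The set $\Pi=\{y_3=P=0,\ R>0\}\subset C$ is invariant under $Z$. On it,
\begin{equation}\label{eq:planar}
\dot x=\rho^{s-3}V(x),\qquad d\log\rho=\frac\kappa2\,(x_1\,dx_2-x_2\,dx_1).
\end{equation}
At a point of $\Pi$ over a zero of $V$, the normal matrix is block diagonal. One block is $(X_j^*F_i)_{i,j\le2}$, and the other is minus its trace. By \eqref{eq:planar}, the eigenvalues are $\rho^{s-3}$ times
\[
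f'(x_1),\qquad f'(x_2),\qquad -f'(x_1)-f'(x_2).
\]

Let $\mathfrak c$ and $\mathfrak c'$ be the counterclockwise boundaries of $[2,4]\times[0,2]$ and $[0,2]\times[0,2]$, both starting at $(2,0)$. The three numbers above are $2,2,-4$ at the corners and $2,-1,-1$, in some order, at the midpoints of the sides. At a corner, the unstable plane of the normal matrix is $\{u_3=0\}$. Each half-side is an orbit of $V$ from a corner to a midpoint, and we check in the Appendix that its lifts to $\Pi$ are separators. Let $\lambda^*\in\Pi$ be the null with $x=(2,0)$ and $\rho=1$. Both squares have area $4$, so \eqref{eq:planar} shows that $\mathfrak c$ and $\mathfrak c'$ lift to two different characteristics from $\lambda^*$ to $\delta_2\lambda^*$.
\end{example}

\section{Sufficient Condition for Covering an Open Set}\label{sec:condition}

We now consider systems that resemble the model at small scales.

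\begin{definition}
A point $\lambda_0\in Y$ is a \textbf{model point} if $h_I(\lambda_0)=0$ for $|I|<s$, $h_I(\lambda_0)=\theta_I$ for $|I|=s$, and the differentials $dh_I(\lambda_0)$, $|I|\le s$, are independent.
\end{definition}

Complete $(h_I)_{|I|<s}$ to coordinates on $Y$ by functions $\mu$ that vanish at $\lambda_0$. For $\xi=(\xi_I)_{2\le|I|<s}$, let $\Lambda_r(\xi,\mu)\in C$ be the point with coordinates $h_I=r^{s-|I|}\xi_I$ and $\mu$. We also write $\delta_\sigma$ for the map $(\xi_I,\mu)\mapsto(\sigma^{s-|I|}\xi_I,\mu)$, so that $\Lambda_r\circ\delta_2=\Lambda_{2r}$. For $r>0$, the field $r^{3-s}Z$ reads
\begin{equation}\label{eq:rescaled}
\dot\xi_I=\sum_i\hat u_i\,\xi_{[i,I]},\qquad
\dot\mu=r\sum_i\hat u_i\,(H_i\mu)\circ\Lambda_r,\qquad
\hat u=(\xi_{[2,3]},\xi_{[3,1]},\xi_{[1,2]}),
\end{equation}
where $\xi_J$ stands for $h_J\circ\Lambda_r$ when $|J|=s$. These equations are smooth in $r$ at $r=0$. Their right-hand side vanishes on the vector space $\cN=\{\hat u=0\}$, whose dimension we denote by $D$.

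Let $\pi=(h_I^*)_{2\le|I|<s}$. The map $(\pi,0)$ carries orbits of the model to orbits of \eqref{eq:rescaled} with $r=0$. Put $o=(\pi(\lambda^*),0)$. Compose the scattering maps, or their inverses, along the image of the lift of $\mathfrak c$, and then apply $\delta_2^{-1}$. Call the result $A_r$, and define $A'_r$ from $\mathfrak c'$ in the same way.

\begin{proposition}\label{prop:maps}
The maps $A_r$ and $A'_r$ are local diffeomorphisms of $\cN$, smooth in $(r,z)$ near $(0,o)$, with the following properties.
\begin{enumerate}
\item[(i)] For $r>0$, the point $\Lambda_r(z)$ is joined to $\Lambda_{2r}(A_rz)$ and to $\Lambda_{2r}(A'_rz)$ by characteristics of length $O(r)$, uniformly in $z$.
\item[(ii)] Both $A_0$ and $A_0'$ fix $o$. In some basis, $DA_0(o)$ and $DA'_0(o)$ are upper triangular with the same diagonal, whose entries lie in $\{1,2^{-1},\dots,2^{-s}\}$.
\end{enumerate}
\end{proposition}

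Since $2^m-DA_0(o)$ is invertible for $m\ge1$, the equation $A_r(b(r))=b(2r)$ has a unique formal solution with $b(0)=o$. Fix a smooth curve $b$ with this Taylor series. For a smooth germ $e\colon(\R,0)\to\cN$, define
\[
(Te)(r)=DA_{r/2}\bigl(b(r/2)\bigr)\,e(r/2).
\]

Going up one scale along $\mathfrak c'$ and returning along $\mathfrak c$ gives the family $G_r=A_r^{-1}\circ A'_r$. Performing a family $W$ one scale lower gives
\[
W^*_r=A_{r/2}\circ W_{r/2}\circ A_{r/2}^{-1}.
\]
A \emph{loop} is a word in $G,G^*,G^{**},\dots$ and their inverses. For a fixed loop $W$, the points $\Lambda_r(z)$ and $\Lambda_r(W_rz)$ are joined by a characteristic of length $O(r)$, and $DW_0(o)$ is unitriangular. The \emph{displacement} of $W$ is $d_W(r)=W_r(b(r))-b(r)$. For $N\ge1$, let $\cL_N$ be the set of loops with
\[
d_W(r)=O(r^{N+1}),\qquad DW_r(b(r))=\mathrm{Id}+O(r^N).
\]
We obtain such loops by playing two scales against each other. For an integer $m$, put
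\[
\cR_mW=(W^*)^{2^m}\,W^{-1}\quad(m\ge0),\qquad \cR_mW=W^*\,W^{-2^{|m|}}\quad(m<0).
\]

\begin{proposition}\label{prop:words}
There are words $W^{(0)}=G,W^{(1)},W^{(2)},\dots$, depending only on $s$ and $D$, such that $W^{(N)}\in\cL_N$ for $N\ge1$. Each $W^{(N)}$ is obtained from $W^{(N-1)}$ by finitely many operations $\cR_m$ with $m\le N+s$.
\end{proposition}

\begin{definition}\label{def:spanning}
A system is \textbf{spanning} at a model point if, for some choice of $\mu$, some $N\ge1$ and some real polynomials $Q_1,\dots,Q_D$, the function
\[
\det\bigl(Q_1(T)d,\dots,Q_D(T)d\bigr)(r),\qquad d=d_{W^{(N)}},
\]
has a nonzero Taylor coefficient of order less than $(D+1)N$ at $r=0$.
\end{definition}

Loops in $\cL_N$ act as translations up to errors of order $r^{2N}$. Spanning says that the available translations exceed these errors in every direction.

\begin{theorem}\label{thm:fill}
Suppose that a system is spanning at a model point $\lambda_0$. For every small $r>0$, each point of some neighborhood of $\Lambda_r(b(r))$ in $\Sigma$ is joined to $\lambda_0$ by a characteristic of length $O(r)$.
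\end{theorem}

\begin{proof}
Write $W=W^{(N)}$. The operator $T$ is invertible on the finite-dimensional space of germs modulo $O(r^{2N})$. Hence there are real numbers $c_i$ with
\begin{equation}\label{eq:carry}
d=\sum_{i=1}^Kc_iT^id+O(r^{2N}).
\end{equation}
Adding zero terms, we may assume that $K>\deg Q_l$ for all $l$. For $\alpha\in\R^K$, put $e_\alpha=\sum_{i=0}^{K-1}\alpha_iT^id$.

The matrix in Definition~\ref{def:spanning} has entries $O(r^N)$. By Cramer's rule, its inverse is $O(r^{1-2N})$. Therefore $\alpha\mapsto e_\alpha(r)$ is onto for small $r>0$, and
\begin{equation}\label{eq:absorb}
\text{every vector of size }O(r^{2N})\text{ equals }e_\beta(r/2)\text{ for some }\beta=O(r).
\end{equation}

Put $C_i=\sum_{l=i+1}^K(|c_l|+1)$, and let $B$ be the box $\{|\alpha_i|\le C_i,\ 0\le i<K\}$. The set $U_r=\{b(r)+e_\alpha(r):\alpha\in B\}$ is a neighborhood of $b(r)$. We show that each of its points can be moved into $U_{r/2}$. All estimates below are uniform in $\alpha\in B$.

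Let $z=b(r)+e_\alpha(r)$, and write $\alpha_0=a+\varphi$ with $a\in\mathbb Z$ and $0\le\varphi<1$. The integer $a$ is bounded, $z-b(r)=O(r^N)$, and $W\in\cL_N$. Taylor's formula and \eqref{eq:carry} give
\[
W_r^{-a}(z)=z-a\,d(r)+O(r^{2N})=b(r)+(Te_{\alpha'})(r)+O(r^{2N}),
\]
where $\alpha'_i=\alpha_{i+1}+\varphi c_{i+1}$ and $\alpha_K=0$. By the definition of $T$ and by \eqref{eq:absorb},
\[
A_{r/2}^{-1}W_r^{-a}(z)=b(r/2)+e_{\alpha'}(r/2)+O(r^{2N})=b(r/2)+e_{\alpha'+\beta}(r/2),\qquad\beta=O(r).
\]
For small $r$, we have $|\alpha'_i+\beta_i|\le C_{i+1}+|c_{i+1}|+1=C_i$. The new point thus lies in $U_{r/2}$.

By Proposition~\ref{prop:maps}, this step is realized by a characteristic of length $O(r)$. Repeat it at the scales $r/2,r/4,\dots$. The lengths sum to $O(r)$, and the endpoints converge to $\Lambda_0(o)=\lambda_0$. The concatenation is the required characteristic.
\end{proof}

\section{Robust Failure in Every Corank at Least Two}\label{sec:corank}

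We first need a spanning system. Let $\G$ be the free Carnot group of rank three and step $s$, in exponential coordinates, with left-invariant generators $X_1,X_2,X_3$. The constants $\theta_I$ define a nonzero covector $\theta$ at the identity that vanishes on all layers but the last. For $j\ge0$, we extend the $X_i$ and $\theta$ by zero to $\G\times\R^j$.

\begin{proposition}\label{prop:example}
For every $j\ge0$, there is a polynomial vector field $\Psi$ on $M'=\G\times\R^j$, vanishing to order at least $s+2$ at the origin, such that the system
\[
h_1=p\cdot X_1,\qquad h_2=p\cdot(X_2+\Psi),\qquad h_3=p\cdot X_3
\]
on $T^*M'$ has a model point at $(0,\theta)$ and is spanning there.
\end{proposition}

This system comes from a distribution of very large corank. We lower the corank by turning all but $c$ of the multipliers into coordinates of the base manifold, which leaves the system unchanged. Put $n_0=2\dim\G$.

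\begin{theorem}\label{thm:main}
Let $n\ge n_0$, let $k$ be odd with $3\le k\le n-2$, and let $M$ be an $n$-manifold that admits a distribution of rank $k$. There is a nonempty open set of distributions $\Delta$ of rank $k$ on $M$ for each of which $\Abn_\Delta(q_0)$ has nonempty interior for some $q_0$. This remains true if only singular curves shorter than any prescribed positive length are allowed.
\end{theorem}

\begin{proof}
Call a distribution \emph{good} if it has a local frame and a nonzero covector $\lambda_0\in\Delta^\perp$, over a point $q_0$, such that:
\begin{enumerate}
\item[(a)] Proposition~\ref{prop:reduction} applies at $\lambda_0$, and the resulting system has a model point at $\lambda_0$ and is spanning there;
\item[(b)] $du_3(E)\ne0$ for some vector $E$ tangent at $\lambda_0$ to the fiber $\Delta^\perp_{q_0}$.
\end{enumerate}

\emph{Good distributions exist.} Put $\ell=(k-3)/2$. Since $3+c+\ell=n-\ell\ge\dim\G$, Proposition~\ref{prop:example} gives a spanning system with $\dim M'=3+c+\ell$. Take linear coordinates $(y,\eta_1,\dots,\eta_{c+\ell})$ on $M'$ adapted to the layers, where $y$ is the first layer. Choose them so that $\theta=d\eta_1$ and $d\eta_2([X_1,X_2])\ne0$ at the origin. On $M'\times\R^\ell$, with new coordinates $w_a$, consider the $k$ fields
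\begin{equation}\label{eq:frame}
X_1,\qquad X_2+\Psi,\qquad X_3,\qquad \partial_{w_a},\qquad\partial_{\eta_{c+a}}-w_a\partial_{\eta_1}\qquad(1\le a\le\ell).
\end{equation}
They are independent near the origin, and the dimension is $3+c+2\ell=n$.

Let $\lambda_0=(0,d\eta_1)$, and let $\zeta_a$ be the momentum of $\eta_a$. The last $2\ell$ fields have Hamiltonians $p_{w_a}$ and $\zeta_{c+a}-w_a\zeta_1$, whose Poisson matrix is invertible when $\zeta_1\ne0$. Their zero set is
\[
Y=\{p_w=0,\ w_a=\zeta_{c+a}/\zeta_1\}.
\]
Forgetting $(w,p_w)$ is a local symplectomorphism from $Y$ to $T^*M'$, and it identifies the reduced system with that of Proposition~\ref{prop:example}. This proves (a). Since $c\ge2$, all covectors $d\eta_1+t\,d\eta_2$ annihilate \eqref{eq:frame} at the origin. The derivative of $u_3$ along this line is $d\eta_2([X_1,X_2])\ne0$, which proves (b).

To place this germ on $M$, take any distribution of rank $k$ and a chart in which it agrees with \eqref{eq:frame} at the origin. Near the origin both are graphs over the same $k$-plane, so a cutoff function glues them.

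\emph{Distributions near a good one are good.} Otherwise, there is a sequence of frames of distributions that are not good, converging in $C^\infty$ on a closed ball around $q_0$ to the given frame. By the special curve lemma (Kriegl and Michor, 1997, Section 2.8), a convergent sequence in a Fr\'echet space has a subsequence of the form $x(1/i)$, where $x$ is a smooth curve and $x(0)$ is the limit. It thus suffices to consider a smooth one-parameter family of frames.

In such a family, the reduced systems vary smoothly. Since $(h_I)_{|I|\le s}$ is a submersion at $\lambda_0$, they have a smooth family of model points. Transport the coordinates $\mu$ to the nearby manifolds $Y$ and recenter them at these points. Then \eqref{eq:rescaled} depends smoothly on the parameter. By Proposition~\ref{prop:scattering}, so do $A$, $A'$ and every Taylor coefficient of $b$. The word $W^{(N)}$ does not change. Hence the nonzero coefficient in Definition~\ref{def:spanning} stays nonzero for small values of the parameter, and so does $du_3(E)$.

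\emph{Good distributions satisfy the conclusion.} Put $\lambda_r=\Lambda_r(b(r))$. As $r\to0$, the normal matrix at $\lambda_r$, multiplied by $r^{3-s}$, converges to that of the model at $\lambda^*$. For small $r$, it is therefore hyperbolic, and its unstable plane $P_r$ converges to $\{u_3=0\}$. The local unstable manifold $\mathcal W$ of $\Sigma$ at $\lambda_r$ is a hypersurface in $C=\Delta^\perp$, with tangent space $du^{-1}(P_r)$.

Choose vectors $E_r\to E$ tangent at $\lambda_r$ to the fibers of $\Delta^\perp$. By (b), $du(E_r)\notin P_r$ for small $r$. Thus $T_{\lambda_r}C=T_{\lambda_r}\mathcal W\oplus\R E_r$, and the projection $\mathcal W\to M$ is a submersion at $\lambda_r$.

Each point of $\mathcal W$ near $\lambda_r$ is joined by a short orbit of $Z$ to a null near $\lambda_r$. Theorem~\ref{thm:fill} joins that null to $\lambda_0$. By Proposition~\ref{prop:reduction}, the resulting characteristics project to singular curves from $q_0$. Their lengths are $O(r)$, and their endpoints cover an open subset of $M$.
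\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Generic distributions}

Belotto da Silva, Parusi\'nski, and Rifford (2025, Corollary 1.5) prove that a generic distribution of corank one has the Sard property. A residual set meets every nonempty open set, so Theorem~\ref{thm:main} supplies the converse in odd rank.

\begin{corollary}\label{cor:generic}
Let $n\ge n_0$ and let $k$ be odd with $3\le k<n$. The Sard property is generic among distributions of rank $k$ on $\R^n$ if and only if $k=n-1$. In particular, corank one is the only positive corank for which it is generic in all large dimensions.
\end{corollary}

Generic distributions of rank at least two are bracket generating, by Thom's transversality theorem. Restricting attention to bracket-generating distributions therefore does not change the conclusion.

\subsection{Polynomial distributions of step two}

Lerario, Rizzi, and Tiberio (2026) ask whether the conjecture holds for real-analytic distributions. The frame \eqref{eq:frame} answers this question in corank two.

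\begin{corollary}\label{cor:poly}
For every odd $n\ge n_0$, there is a distribution on a ball in $\R^n$, spanned by polynomial vector fields and with growth vector $(n-2,n)$ at every point, for which $\Abn_\Delta(0)$ has nonempty interior.
\end{corollary}

Indeed, take $c=2$ in \eqref{eq:frame}. The bracket of $\partial_{w_1}$ and $\partial_{\eta_3}-w_1\partial_{\eta_1}$ is $-\partial_{\eta_1}$, and $[X_1,X_2+\Psi]$ has a nonzero $\eta_2$-component at the origin. So the distribution has step two near the origin. Its nilpotent approximations are Carnot groups of step two, all of which have the Sard property.

\subsection{Corank one}

The proof of Theorem~\ref{thm:main} uses $c\ge2$ only to obtain (b). When $c=1$, condition (a) still holds on a nonempty open set. The fibers of $\Delta^\perp\to M$ are then lines, so the projection of the hypersurface $\mathcal W$ has rank at least $n-1$.

\begin{corollary}\label{cor:one}
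For every even $n\ge n_0$, there is a nonempty open set of distributions of corank one on $\R^n$ for each of which some $\Abn_\Delta(q_0)$ contains a smooth hypersurface.
\end{corollary}

\section{Conclusion}\label{sec:conclusion}

We asked in which coranks the Sard conjecture holds generically. In odd rank, singular curves branch along networks that persist under perturbation, and branching at all small scales lets their lifts cover a hypersurface. In corank one, that hypersurface projects to a set of measure zero. From corank two on, it can project onto an open set.

Two questions remain outside our argument. The first concerns even rank, where the reduction to three Hamiltonians is not available. The second is the least dimension in which the conjecture fails robustly.

\begingroup
\small
\section*{References}
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Agrachev, A. (2014). Some open problems. In \emph{Geometric Control Theory and Sub-Riemannian Geometry}, Springer INdAM Series 5, 1--13.

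Agrachev, A., Gentile, A., and Lerario, A. (2015). Geodesics and horizontal-path spaces in Carnot groups. \emph{Geom. Topol.} 19, 1569--1630.

Belotto da Silva, A., Figalli, A., Parusi\'nski, A., and Rifford, L. (2022). Strong Sard conjecture and regularity of singular minimizing geodesics for analytic sub-Riemannian structures in dimension 3. \emph{Invent. Math.} 229, 395--448.

Belotto da Silva, A., Parusi\'nski, A., and Rifford, L. (2025). Abnormal singular foliations and the Sard conjecture for generic co-rank one distributions. \emph{Rev. Mat. Iberoam.} 41, 1599--1628. arXiv:2310.20284.

Boarotto, F. and Vittone, D. (2020). A dynamical approach to the Sard problem in Carnot groups. \emph{J. Differential Equations} 269, 4998--5033.

Bonatti, C. and D\'iaz, L. J. (1996). Persistent nonhyperbolic transitive diffeomorphisms. \emph{Ann. of Math.} 143, 357--396.

Chitour, Y., Jean, F., and Tr\'elat, E. (2006). Genericity results for singular curves. \emph{J. Differential Geom.} 73, 45--73.

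Delshams, A., de la Llave, R., and Seara, T. M. (2008). Geometric properties of the scattering map of a normally hyperbolic invariant manifold. \emph{Adv. Math.} 217, 1096--1153.

Fenichel, N. (1979). Geometric singular perturbation theory for ordinary differential equations. \emph{J. Differential Equations} 31, 53--98.

Kriegl, A. and Michor, P. W. (1997). \emph{The Convenient Setting of Global Analysis}. American Mathematical Society.

Kupka, I. (1965). Counterexample to the Morse--Sard theorem in the case of infinite-dimensional manifolds. \emph{Proc. Amer. Math. Soc.} 16, 954--957.

Le Donne, E., Montgomery, R., Ottazzi, A., Pansu, P., and Vittone, D. (2016). Sard property for the endpoint map on some Carnot groups. \emph{Ann. Inst. H. Poincar\'e C} 33, 1639--1666.

Lerario, A., Rizzi, L., and Tiberio, D. (2026). A sub-Riemannian endpoint map with no regular values. arXiv:2609.05991.

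Montgomery, R. (2002). \emph{A Tour of Subriemannian Geometries, Their Geodesics and Applications}. American Mathematical Society.

Parnell, C. E., Haynes, A. L., and Galsgaard, K. (2010). Structure of magnetic separators and separator reconnection. \emph{J. Geophys. Res.} 115, A02102.

R\'enyi, A. (1957). Representations for real numbers and their ergodic properties. \emph{Acta Math. Acad. Sci. Hungar.} 8, 477--493.

Rifford, L. (2023). Subdifferentials and minimizing Sard conjecture in sub-Riemannian geometry. \emph{J. \'Ec. polytech. Math.} 10, 1195--1244.

Wang, B. and Zelenko, I. (2026). An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps. arXiv:2610.24080.

Zelenko, I. and Zhitomirskii, M. (1995). Rigid paths of generic 2-distributions on 3-manifolds. \emph{Duke Math. J.} 79, 281--307.

\endgroup

\appendix
\section{Appendix}

\subsection{Proof of Proposition \ref{prop:reduction}}

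The zero set of functions with invertible Poisson matrix is a symplectic submanifold. The Hamiltonian field of $\phi_i|_Y$ is $H_{\phi_i}+\sum_{a\ge4}c_{ia}H_{\phi_a}$, where the $c_{ia}$ are the unique coefficients that make this field tangent to $Y$. A characteristic is therefore a nonvanishing curve in $\Delta^\perp$ with $\dot\lambda=\sum_{a\le k}v_aH_{\phi_a}$. The existence of such a lift is the standard characterization of singular curves (Montgomery, 2002, Chapter 5).

\subsection{Proof of Proposition \ref{prop:scattering}}

We use the following form of Fenichel (1979, Theorem 9.1). Suppose that a smooth field vanishes on $\cN$, and that its linearization at a point has no eigenvalue on the imaginary axis in the directions normal to $\cN$. Then the points whose forward orbits stay nearby form a smooth manifold $\mathcal W^s$. These orbits converge to points of $\cN$. The limit map $\mathcal W^s\to\cN$ is a smooth submersion, and its fibers are tangent to the stable eigenspaces. The convergence is exponential, together with first derivatives. The same holds in backward time for $\mathcal W^u$. Parameters are covered by treating them as constant coordinates.

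Take $\mathcal W^u$ at $a$ and $\mathcal W^s$ at $a'$, and extend them along the separator by the flow. Both are hypersurfaces with two-dimensional fibers. Since there is a positive eigenvalue at $a'$, some solution of the linearized equation is unbounded at $+\infty$. Hence the solutions bounded at $+\infty$ are exactly those tangent to $\mathcal W^s$. They converge exponentially to vectors tangent to $\cN$, and they tend to zero exactly when they are tangent to the fiber. The corresponding statements hold at $-\infty$.

Condition (ii) therefore says that the unstable fiber of $a$ is transverse to $\mathcal W^s$, and that the stable fiber of $a'$ is transverse to $\mathcal W^u$. The intersection $\Gamma$ of $\mathcal W^u\cap\mathcal W^s$ with a section transverse to the flow is then a manifold of dimension $\dim\cN$. Its tangent space meets that of each fiber only in zero. So both limit maps restrict to local diffeomorphisms $\Gamma\to\cN$, and $S$ is the forward one composed with the inverse of the backward one. These transversality conditions are open, and the implicit function theorem gives smooth dependence on parameters. (For nearby nulls, the signs in (i) refer to real parts, which is all that this argument uses.)

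\subsection{Proof of Proposition \ref{prop:maps}}

\emph{The lifted half-sides are separators of the model.} Consider one on which $x_2$ is constant; the other case is symmetric. A linearized solution $v$ tangent to $\Pi$ satisfies
\[
\frac d{dt}\,dx_2(v)=2\rho^{s-3}\,dx_2(v).
\]
The unstable fiber of the corner lies in $\Pi$ and is transverse there to the $\rho$-direction. It therefore carries a solution $v^u$ with $dx_2(v^u)\ne0$. This solution tends to zero at $-\infty$ and is unbounded at $+\infty$.

Let $v^s$ be a solution tangent to the stable fiber of the other end and not proportional to $Z$. The form $\omega$ is constant on pairs of solutions, so $\omega(v^s,v)=0$ for every $v$ bounded at $+\infty$. If $v^s$ were bounded at $-\infty$, then also $\omega(v^s,v^u)=0$. These solutions span $TC$, so $v^s$ would lie in $\ker\omega|_C=\R Z$, a contradiction.

\emph{Their images are separators of \eqref{eq:rescaled} at $r=0$.} The normal matrices agree, because their entries are brackets of degree three. The map $d\pi$ carries linearized solutions to linearized solutions and preserves convergence to zero. Suppose that $d\pi(v)$ is bounded at one end. It then converges exponentially to a vector tangent to $\cN$, so $du(v)$ is integrable there. Since $u$ is also integrable, the equation
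\[
\dot v=\sum_iu_i\,DH_i\,v+\sum_idu_i(v)\,H_i
\]
shows that $v$ is bounded at that end. Hence $d\pi(v^u)$ and $d\pi(v^s)$ satisfy Definition~\ref{def:separator}(ii).

Proposition~\ref{prop:scattering} now shows that $A_r$ and $A'_r$ are smooth families of local diffeomorphisms, and both fix $o$ at $r=0$. Along their orbits, $\int|\hat u|\,dt$ is uniformly bounded, and the velocity in $Y$ is $r\sum_i\hat u_iH_i$. This proves (i).

\emph{The common flag.} Let $L$ be either $DA_0(o)$ or $DA'_0(o)$. We construct a filtration of $\cN$ on whose quotients $L$ acts by scalars, with the same filtration and scalars in both cases. At $r=0$, the coordinate $\mu$ is conserved. So $L$ preserves $\cN^0=\cN\cap\{\mu=0\}$ and is the identity on $\cN/\cN^0$.

For $r=0$ and $\mu=0$, equation \eqref{eq:rescaled} has the form $\dot\xi=\sum_i\hat u_iE_i(\xi)$. Each $E_i$ is an affine field that is $\pi$-related to the model field $H_i$. Let $\cF_j$ be the space of vectors $\xi$ with $\xi_I=0$ for $|I|>j$, so that $\cF_1=0$. The linear part $N_i$ of $E_i$ maps $\cF_j$ into $\cF_{j-1}$. A variation $\xi'$ of a chain of separators satisfies
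\[
\dot\xi'=\sum_i\hat u_iN_i\xi'+\sum_id\hat u_i(\xi')\,E_i(\xi),
\]
with integrable coefficients. Let $U$ be the transport of the homogeneous part of this equation along the whole chain. Then $(U-\mathrm{Id})\cF_j\subset\cF_{j-1}$. The homogeneous transport preserves the family of spaces $\operatorname{im}d\pi$ along the chain, and these spaces contain the vectors $E_i(\xi)$. With $\cE=\operatorname{im}d\pi(\lambda^*)$, variation of constants gives
\[
L\xi'\in\delta_2^{-1}U\xi'+\cE\quad(\xi'\in\cN^0),\qquad \delta_2^{-1}U\cE=\cE.
\]
Consequently, for $2\le j<s$, the map $L-2^{j-s}\mathrm{Id}$ sends $\cN^0\cap(\cE+\cF_j)$ into $\cN^0\cap(\cE+\cF_{j-1})$.

It remains to treat $\cN^0\cap\cE$. The map $\pi$ does not depend on $p_1,p_2,p_3$, so this space is the image of the tangent plane at $\lambda^*$ to the null surface $\Sigma$ of the model. By local uniqueness, $\pi$ intertwines the scattering maps. On $\Sigma$, the scattering maps of the model preserve $\omega$. After composition with $\delta_2^{-1}$, the map around either square fixes the dilation orbit of $\lambda^*$ pointwise and multiplies the area form $\omega|_\Sigma$ by $2^{-s}$. Its derivative thus acts by $1$ on the tangent line to that orbit and by $2^{-s}$ on the quotient. The image of this line completes the filtration and proves (ii).

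\subsection{Proof of Proposition \ref{prop:words}}

Suppose that $\Lambda$ is a homomorphism from a group of loops, closed under $*$, to a vector space of dimension at most $D^2+D$. Suppose also that $\Lambda(W^*)=B\Lambda(W)$ for a linear map $B$. Then $\Lambda(\cR_mW)$ is a nonzero multiple of $(B-2^{-m})\Lambda(W)$. If the eigenvalues of $B$ are numbers $2^{-m}$ with $m$ in a given finite range, apply each corresponding $\cR_m$ exactly $D^2+D$ times. By the Cayley--Hamilton theorem, the resulting loop lies in $\ker\Lambda$. We use this observation three times.

First, let $\Lambda(W)$ be the $j$th superdiagonal of $DW_0(o)$, on the group where the earlier superdiagonals vanish. Conjugation by $DA_0(o)$ multiplies its entries by numbers $2^{-m}$ with $|m|\le s$. Taking $j=1,\dots,D-1$ in turn, we reach a loop with $DW_0(o)=\mathrm{Id}$.

Second, on the group of such loops, let $\Lambda(W)$ be the coefficient of $r$ in $d_W$. Here $B=\frac12DA_0(o)$, so $1\le m\le s+1$. The result is a loop $W^{(1)}\in\cL_1$.

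Third, for $W\in\cL_N$, write
\[
d_W(r)=r^{N+1}v+O(r^{N+2}),\qquad DW_r(b(r))=\mathrm{Id}+r^NL+O(r^{N+1}).
\]
By Taylor's formula, $\cL_N$ is a group and $\Lambda(W)=(v,L)$ is a homomorphism with kernel $\cL_{N+1}$. The difference $A_{r/2}(b(r/2))-b(r)$ is flat, so $W^*\in\cL_N$ and
\[
\Lambda(W^*)=\bigl(2^{-N-1}DA_0(o)\,v,\ \ 2^{-N}DA_0(o)\,L\,DA_0(o)^{-1}\bigr).
\]
The range is now $N-s\le m\le N+1+s$, and we obtain $W^{(N+1)}$.

\subsection{Proof of Proposition \ref{prop:example}}

We start from $\Psi=0$, where the words $W^{(N)}$ with $N>s$ have no displacement. We then show that perturbations displace them in all directions.

\emph{Step 1: the unperturbed system.} The functions $h_I$, $|I|\le s$, are linear coordinates on the fibers of $T^*\G$, so $\lambda_0=(0,\theta)$ is a model point. Take $\mu=(\vartheta,g,\iota)$, where $\vartheta=(h_I-\theta_I)_{|I|=s}$, $g\in\G$ and $\iota\in T^*\R^j$. Write $\delta_\sigma$ also for the dilations of $\G$. In \eqref{eq:rescaled}, $\vartheta$ and $\iota$ are constant, the equation for $\xi$ involves only $\xi$ and $\vartheta$, and $\dot g=r\sum_i\hat u_iX_i(g)$. Hence $A_r$, $A_r'$ and every loop have the form
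\begin{equation}\label{eq:form}
(\xi,\vartheta,g,\iota)\longmapsto\bigl(\Xi(\xi,\vartheta),\ \vartheta,\ g\cdot\delta_r\gamma(\xi,\vartheta),\ \iota\bigr),
\end{equation}
with $\Xi$ and $\gamma$ independent of $r$.

Let $\gamma_0$ be the value of $\gamma$ for $A$ at $o$. The equation $g^*\gamma_0=\delta_2g^*$ has a unique solution in $\G$, found layer by layer. Then $b(r)=(\pi(\lambda^*),0,\delta_rg^*,0)$ satisfies $A_r(b(r))=b(2r)$ exactly. By \eqref{eq:form}, $d_W(r)$ and $DW_r(b(r))$ are polynomials in $r$ of degree at most $s$. Therefore
\begin{equation}\label{eq:trivial}
W_r(b(r))=b(r),\qquad DW_r(b(r))=\mathrm{Id}\qquad\text{for all }W\in\cL_{s+1}.
\end{equation}

The fields $X_1^*,X_2^*$ of Example~\ref{ex:model} are left-invariant on a Heisenberg group with coordinates $(y_1,y_2,R)$. The homomorphism sending $X_1,X_2,X_3$ to $X_1^*,X_2^*,0$ makes these coordinates into homogeneous polynomials on $M'$. The image of $g^*$ is $(2,0,1)$, since both points solve the image of the equation defining $g^*$. Along the path of any word starting at $\Lambda_r(b(r))$, the functions $y_1,y_2,R$ thus follow the corresponding model path, dilated by $r$. Put
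\[
\chi=y_2\,(y_2^2-R)(y_2^2-4R)(y_1^2-4R)(y_1^2-16R).
\]
On such a path, $\chi$ vanishes everywhere except on the separators over the side $x_1=0$ of $\mathfrak c'$. Call these separators \emph{exposed}. On an exposed separator, $\chi\ne0$, $u_1=u_3=0$, and $R$ is a positive constant. Its projection to $M'$ is an integral curve of $X_2$.

\emph{Step 2: admissible perturbations.} Call $\Psi$ \emph{admissible} if it is $\chi^{s+2}$ times a polynomial vector field. Put $\psi=p\cdot\Psi$, replace $h_2$ by $h_2+\varepsilon\psi$, and keep the functions $\mu$. On $\{\chi=0\}$, this changes neither the $h_I$ with $|I|\le s$ nor their differentials. So $\lambda_0$ remains a model point, and $A_r(b(r))=b(2r)$ still holds. Let $d'_W$ be the derivative of $d_W$ in $\varepsilon$ at $\varepsilon=0$, and let $T$ denote the unperturbed operator. By \eqref{eq:trivial}, $d'_W$ is additive in $W\in\cL_{s+1}$, and $d'_{W^*}=Td'_W$. Hence
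\begin{equation}\label{eq:fox}
d'_{\cR_mW}\ \text{ is a nonzero constant times }\ (T-2^{-m})\,d'_W.
\end{equation}

Give the coordinates of $\R^j$ weight $1$, and give the momentum of a coordinate of weight $w$ the weight $s-w$. Say that $\Psi$ has \emph{order} $m$ if $\psi$ is homogeneous of weight $s-1+m$. Every admissible field is a finite sum of admissible fields of positive orders. Let $S_\sigma$ be the linear map that fixes $\xi$ and $\vartheta$ and dilates $g$ and $\iota$ by their weights. If $\Psi$ has order $m$, then $S_\sigma$ conjugates \eqref{eq:rescaled} with parameters $(r,\sigma^m\varepsilon)$ to \eqref{eq:rescaled} with parameters $(\sigma r,\varepsilon)$. Also $S_\sigma b(r)=b(\sigma r)$.

From now on, let $W=W^{(s+1)}$. The conjugacy shows that, for $\Psi$ of order $m$,
\begin{equation}\label{eq:homogeneous}
d'_W(r)=r^mS_r\,v(\Psi)
\end{equation}
for a vector $v(\Psi)\in\cN$ independent of $r$. It also shows that $\mathsf A=S_r^{-1}DA_{r/2}(b(r/2))S_{r/2}$ is independent of $r$, so that
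\begin{equation}\label{eq:spectrum}
T(r^mS_rv)=r^mS_r\,(2^{-m}\mathsf Av).
\end{equation}
By \eqref{eq:form}, $\mathsf A$ is block triangular. Its $(\xi,\vartheta)$-block is that of $DA_0(o)$. Right translations of $\G$ have unitriangular derivatives, so the remaining eigenvalues are those of $S_{1/2}$. All eigenvalues of $\mathsf A$ thus lie in $\{1,2^{-1},\dots,2^{-s}\}$.

\emph{Step 3: the first variation.} Fix a small $r>0$. The unperturbed path of $W$ from $\lambda_r=\Lambda_r(b(r))$ is a closed chain of separators. Moving its starting point in a direction $J_0\in T_{\lambda_r}\Sigma$ gives a variation $J$ of the chain. By \eqref{eq:trivial}, its final value is again $J_0$. Differentiating the chain in $\varepsilon$ gives a variation $K$, with initial value $0$ and final value $D\Lambda_r\,d'_W(r)$. In canonical coordinates, along each separator,
\begin{align*}
\dot J&=\sum_iu_i\,DH_i\,J+\sum_i\beta_iH_i, & dh_i(J)&=0,\\
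\dot K&=\sum_iu_i\,DH_i\,K+\sum_i\beta'_iH_i+u_2H_\psi, & dh_i(K)&=-\delta_{i2}\psi,
\end{align*}
where $\beta$ and $\beta'$ are the variations of $u$. They are integrable, by Proposition~\ref{prop:scattering}. The matrices $DH_i$ are Hamiltonian, so $\frac d{dt}\omega(J,K)=\beta_2\psi+u_2\,d\psi(J)$. Summing over the chain gives
\begin{equation}\label{eq:melnikov}
\omega\bigl(J_0,D\Lambda_r\,d'_W(r)\bigr)=\Phi(\Psi):=\sum\pm\int\bigl(\beta_2\psi+u_2\,d\psi(J)\bigr)\,dt.
\end{equation}
The sum runs over the passages along exposed separators, and each sign records the direction of travel.

\emph{Step 4: the vectors $v(\Psi)$ span $\cN$.} Since $\Sigma$ is symplectic at $\lambda_r$, it suffices to show that $\Phi\ne0$ whenever $J_0\ne0$. Suppose that $\Phi$ vanishes on all admissible fields. It is continuous in the $C^1$ norm on the compact projection of the chain. By polynomial approximation, it then vanishes on every smooth field with compact support in $\{\chi\ne0\}$.

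Consider the factors of $W$ that carry no star. The word $W^*$ has no such factors. By induction on the operations $\cR_m$, there is therefore at least one, and either all equal $G$ or all equal $G^{-1}$. Fix an exposed separator $\Gamma$ traversed by one of them, and a point $q$ of its projection.

Any exposed separator of the chain whose projection contains $q$ coincides with $\Gamma$. Indeed, both projections are integral curves of $X_2$ with the same $R$ and the same range of $y_2$, and the covector is determined by $(y_1,y_2,R)$. Each star divides the value of $R$ on exposed separators by $4$, so only unstarred factors traverse $\Gamma$. They traverse it in the same direction. They also start at the same point, since scattering maps are injective.

Let $P_1,\dots,P_\nu$ be the parts of $W$ performed before these factors. Each $P_a$ is a loop, so its derivative at $b(r)$ tends to a unitriangular matrix as $r\to0$. We may assume that $r$ is so small that the sum of these derivatives is invertible. The sum of the variations $J$ over all passages along $\Gamma$ is then a linearized solution with nonzero limits. In particular, it is not proportional to $Z$.

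Denote this sum by $J=(J_q,J_p)$, and the corresponding sum of the $\beta$ by $\beta$. For every $\Psi$ supported near $q$, we have
\[
\int\bigl((\beta_2\,p+u_2J_p)\cdot\Psi+u_2\,p\cdot D\Psi\,J_q\bigr)\,dt=0.
\]
Here $p\ne0$ and $u_2\ne0$. Taking $\Psi$ to vanish on the projected arc shows that $J_q=aX_2$ near $q$, for some function $a(t)$. Replace $J$ by $\tilde J=J-aH_2$ and $\beta$ by $\tilde\beta=\beta-(0,\dot a,0)$. The differential equation for $J$ is preserved, and the integrand changes by the total derivative of $a\psi$. Since $\tilde J_q=0$, the $q$-component of the equation gives $\sum_i\tilde\beta_iX_i=0$, so $\tilde\beta=0$. The integral identity then gives $\tilde J_p=0$. Thus $J$ is proportional to $Z=u_2H_2$ at one point of $\Gamma$, and hence everywhere. This is a contradiction.

\emph{Step 5: choosing the orders.} Fix finitely many homogeneous admissible fields whose vectors $v(\Psi)$ span $\cN$. Let $\Psi$ be one of them, of order $m$. Then $R^i\Psi$ has order $m+2i$. Since $R$ is constant on each exposed separator, \eqref{eq:melnikov} gives
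\[
\Phi(R^i\Psi)=\sum_{a=1}^{n_1}(\alpha_a+i\,\alpha'_a)\,R_a^{\,i},\qquad R_a>0,
\]
where $n_1$ is the number of exposed passages. This sequence satisfies a linear recurrence of order $2n_1$ that can be run in both directions. If it is nonzero at $i=0$, it cannot vanish at $2n_1$ consecutive indices.

By \eqref{eq:homogeneous} and \eqref{eq:melnikov}, there is thus a constant $n_2$ with the following property. For every proper subspace of $\cN$ and every integer $m_0\ge0$, some admissible $\Psi$ with order in $(m_0,m_0+n_2]$ has $v(\Psi)$ outside that subspace. Given $N\ge s+1$, we may therefore choose admissible fields $\Psi_1,\dots,\Psi_D$ in turn so that the vectors $v_l=v(\Psi_l)$ are independent and the orders satisfy
\[
m_1>N+s,\qquad m_{l+1}>m_l+s,\qquad m_D\le N+D(s+n_2).
\]

\emph{Step 6: the determinant.} Perturb by $\varepsilon\sum_l\Psi_l$, and let $d$ be the displacement of $W^{(N)}$. It vanishes at $\varepsilon=0$. By \eqref{eq:fox}, \eqref{eq:homogeneous} and Proposition~\ref{prop:words},
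\[
d'=Q(T)\sum_lr^{m_l}S_rv_l,
\]
where $Q$ is a nonzero polynomial whose roots are numbers $2^{-m}$ with $m\le N+s$. By \eqref{eq:spectrum}, the space $r^{m_l}S_r\cN$ is invariant under $T$, with eigenvalues among $2^{-m_l},\dots,2^{-m_l-s}$. These $D$ sets of eigenvalues are disjoint and contain no root of $Q$. By the Chinese remainder theorem, there are real polynomials $Q_l$ with $Q_l(T)d'=r^{m_l}S_rv_l$.

With these polynomials, the determinant in Definition~\ref{def:spanning} for the perturbed system is
\[
\varepsilon^D\,r^{m_1+\dots+m_D}\,(\det S_r)\,\det(v_1,\dots,v_D)+\varepsilon^{D+1}\Theta(r,\varepsilon),
\]
with $\Theta$ smooth. The first term is a nonzero monomial in $r$ of degree at most
\[
DN+D^2(s+n_2)+Ds.
\]
Since $n_2$ does not depend on $N$, we can fix $N$ so large that this degree is less than $(D+1)N$. The corresponding Taylor coefficient is nonzero for small $\varepsilon\ne0$. The field $\varepsilon\sum_l\Psi_l$ therefore has the required properties. \qed

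\end{document}
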